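\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,esint}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\sn}{\mathrm{sn}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The sharp Dynkin bound in Ricci comparison geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal constant for comparison geometry under a Dynkin bound on the negative part of the Ricci curvature. On a complete manifold of dimension $n\geq3$, any bound smaller than $\frac{n-1}{n-2}$ gives a Bishop--Gromov inequality with the Euclidean exponent, the Poincar\'e inequality and the Cheng--Yau gradient estimate. The threshold previously known was $\frac1{n-2}$. The last two estimates fail at $\frac{n-1}{n-2}$, and volume comparison and Gromov precompactness fail above it. We also prove volume convergence, the cone structure of tangent cones and differentiable stability for non-collapsed limits under a uniform Kato bound, without the Dini condition assumed in earlier work. The main tool is a conformal change after which the weighted connection of Wylie and Yeroshkin has Ricci curvature bounded below.
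\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on Ricci curvature control the volume of balls, the heat kernel and the structure of Gromov--Hausdorff limits. Gallot \cite{Gal88} and Petersen--Wei \cite{PW97} showed that much of this control survives when the negative part of the Ricci curvature is only small in $L^p$, $p>n/2$. A scale invariant alternative comes from the theory of Schr\"odinger operators. Let $\Ric_-(x)$ be the least non-negative number with $\Ric_x\geq-\Ric_-(x)g_x$, let $H$ be the heat kernel, and for $0<T\leq\infty$ set
\[
 k_T(M,g)=\sup_{x\in M}\int_0^T\!\!\int_M H(t,x,y)\Ric_-(y)\,dy\,dt .
\]
An upper bound on $k_T$ is called a \emph{Dynkin bound}. A family of manifolds satisfies a \emph{uniform Kato bound} if $k_t\leq\eta(t)$ for small $t$, for a single function $\eta$ with $\eta(t)\to0$ as $t\to0$.

Following Zhang--Zhu \cite{ZZ18}, Rose \cite{Ros19} and Carron \cite{Car19} derived Li--Yau estimates from a small Dynkin bound. In \cite{Car19} the hypothesis is $k_T\leq\frac1{16n}$. The best result we know of is due to Carron, Mondello and Tewodrose \cite{CMT23}. If $k_T<\frac1{n-2}$, then $M$ is quantitatively bi-Lipschitz to a weighted manifold that satisfies a curvature-dimension condition with a finite dimension $N>n$. Volume doubling and the Poincar\'e inequality follow. The same authors developed a structure theory for limit spaces \cite{CMT24,CMT22,CMT23}. In the non-collapsed case it assumes a Dini condition on $\eta$, called a \emph{strong} Kato bound, which is used to compare volumes at very different scales.

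This theory leaves two questions. What is the largest Dynkin bound under which the comparison theory holds? Is the Dini condition needed? We show that the answer to the first is
\[
 \gamma=\frac{n-1}{n-2},
\]
and that the basic structure theorems hold without the Dini condition.

Both answers come from the approach of Wylie and Yeroshkin \cite{WY16} to manifolds with density. For a metric $\tg$ with Levi-Civita connection $\widetilde\nabla$ and a function $f$, they study the torsion free connection
\[
 \nabla^\alpha_XY=\widetilde\nabla_XY-\alpha(X)Y-\alpha(Y)X,\qquad \alpha=\frac{df}{n-1}.
\]
Its Ricci tensor is the case $N=1$ of the Bakry--\'Emery tensor
\[
 \Ric_f^N=\Ric_{\tg}+\Hess_{\tg}f-\frac{df\otimes df}{N-n}.
\]
Its geodesics are those of $\tg$, with the parameter $ds=e^{-2f/(n-1)}dt$. In this parameter the volume element obeys the same differential inequality as on an unweighted manifold of dimension $n$.

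Our manifolds carry no density, so we supply one. For a positive function $\phi$, take $\tg=\phi^{2\gamma}g$ and $\alpha=d\log\phi$. Then (see Proposition~\ref{Prop:Conformal})
\begin{equation}\label{Key}
 \Ric^{\nabla^\alpha}\geq\Ric_g-\gamma\,\frac{\Delta\phi}{\phi}\,g .
\end{equation}
A Dynkin bound below $\gamma$ produces a function $\phi$, bounded above and away from zero, for which the right side is bounded below. With $N>n$ in place of $N=1$, the coefficient available in \eqref{Key} is less than $\frac1{n-2}$, and the volume exponent is $N$. Passing to the connection improves both to their optimal values.

Several ingredients have earlier sources. Absorbing a Dynkin bound by a bounded conformal change is the idea of \cite{CMT23}, and rests on Sturm's formula for time changes \cite{Stu18}. Similar conformal metrics appear in Shen--Ye \cite{SY97}, and our connection belongs to a family introduced by Li--Xia \cite{LX17}; see also \cite{BF23}. The Riccati inequality for $\Ric_f^1$ is due to Wylie \cite{Wyl17}, and Poincar\'e inequalities for bounded weights in this range were proved by Fujitani \cite{Fuj22}. The number $\gamma$ is familiar from spectral lower bounds on Ricci curvature. It occurs in the work of Li--Wang \cite{LW06} on ends, and in the theorems of Antonelli--Xu \cite{AX24} on the diameter and total volume of closed manifolds. As far as we know, it has not been identified before as the threshold for the local theory.

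The results are stated in Section~\ref{Sec:Results}. We construct the connection in Section~\ref{Sec:Connection} and prove the comparison theorems in Section~\ref{Sec:Comp}. Section~\ref{Sec:Limits} treats limit spaces, and Section~\ref{Sec:Examples} gives the examples that show sharpness.

\section{Definitions and statement of results}\label{Sec:Results}

Manifolds are connected, complete, without boundary and of dimension $n\geq3$. We write $\Delta=\operatorname{tr}\Hess$ and $P_t=e^{t\Delta}$. The volume of a set $A$ is $|A|$, and $\omega_n$ is the volume of the unit ball in $\R^n$. The quantity $k_T$ is non-decreasing and subadditive in $T$, and $k_T(M,c^2g)=k_{T/c^2}(M,g)$.

\subsection{Comparison theorems}

\begin{theorem}[Volume comparison]\label{Thm:Vol}
Suppose that $k_T(M,g)\leq\kappa<\gamma$, and put $a=1-\kappa/\gamma$. Then for all $x\in M$ and $0<r\leq R$,
\[
 \frac{|B(x,R)|}{R^n}\leq a^{-7n}\exp\Big(\frac{\kappa R^2}{6a^5T}\Big)\,\frac{|B(x,r)|}{r^n}.
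\]
\end{theorem}

Letting $r\to0$ gives a Euclidean upper bound for $|B(x,R)|$. Carron \cite{Car19} obtained such a bound under additional hypotheses, for example a Sobolev inequality. The constant in Theorem~\ref{Thm:Vol} does not depend on $r$, and for $R^2\leq T$ it tends to $1$ as $\kappa\to0$. This is the property that replaces the Dini condition.

\begin{theorem}\label{Thm:PI}
Suppose that $k_T(M,g)\leq\kappa<\gamma$, and let $B=B(x,r)$ with $r^2\leq T$.
\begin{enumerate}
\item For $1\leq p<\infty$ there is $C=C(n,\kappa,p)$ such that every smooth function $u$, with mean $u_B$ on $B$, satisfies
\[
 \int_B|u-u_B|^p\leq Cr^p\int_{B(x,Cr)}|\nabla u|^p .
\]
\item There is $C=C(n,\kappa)$ such that every harmonic function $u$ on $B$ satisfies $|\nabla u|(x)\leq\frac Cr\fint_B|u|$. If $u>0$, then $|\nabla\log u|(x)\leq C/r$.
\end{enumerate}
\end{theorem}

Since $\gamma>1$, the hypothesis $k_T\leq1$ is enough in every dimension. The theorems have the following consequences in analysis and topology.

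\begin{corollary}\label{Cor:Analysis}
If $k_T(M,g)\leq\kappa<\gamma$, then for $t<T$ and some $C=C(n,\kappa)$,
\[
 \frac{e^{-Cd(x,y)^2/t}}{C\,|B(x,\sqrt t)|}\leq H(t,x,y)\leq\frac{C\,e^{-d(x,y)^2/(Ct)}}{|B(x,\sqrt t)|}.
\]
If $M$ is non-compact and $k_\infty<\gamma$, then positive harmonic functions are constant, and the Riesz transform $\nabla(-\Delta)^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$.
\end{corollary}

\begin{corollary}\label{Cor:Top}
Fix $\kappa<\gamma$ and $T<\infty$.
\begin{enumerate}
\item The pointed $n$-manifolds with $k_T\leq\kappa$ form a precompact class in the pointed Gromov--Hausdorff topology. Every limit has Hausdorff dimension at most $n$.
\item There is $\varepsilon=\varepsilon(n,\kappa)>0$ such that, if $M$ is closed, $k_T\leq\kappa$ and $\diam(M)^2\leq\varepsilon T$, then $\pi_1(M)$ is virtually nilpotent and $b_1(M)\leq n$.
\end{enumerate}
\end{corollary}

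\subsection{Sharpness}

The number $\gamma$ turns out to be the cost, measured by $k_T$, of the neck in a connected sum.

\begin{theorem}\label{Thm:Sharp}
Let $n\geq3$.
\begin{enumerate}
\item Neither part of Theorem~\ref{Thm:PI}, with $p<n$, holds with a constant that is uniform over all manifolds with $k_T<\gamma$.
\item For every $\kappa>\gamma$ there is a manifold with $k_\infty<\kappa$ that has a non-constant bounded harmonic function, and whose Riesz transform is unbounded on $L^p$ for $p\geq n$.
\item Let $\kappa>\gamma$, $T<\infty$ and $m\geq1$. The connected sum of $m+1$ copies of the $n$-torus has a metric with $k_T<\kappa$ and diameter at most $3\sqrt n$ that contains $m$ points at mutual distance at least $1$.
\end{enumerate}
\end{theorem}

So a uniform $L^2$ Poincar\'e inequality holds on the class $k_T\leq\kappa$ if and only if $\kappa<\gamma$. By (3), both parts of Corollary~\ref{Cor:Top} fail for $\kappa>\gamma$, and so does any uniform volume comparison.

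\begin{remark}
We do not know whether volume doubling and precompactness hold at the single value $\kappa=\gamma$.
\end{remark}

\subsection{Non-collapsed limits}

\begin{theorem}\label{Thm:Limits}
Let $(M_i,g_i,o_i)$ be $n$-manifolds that satisfy a uniform Kato bound and $\inf_i|B(o_i,1)|>0$. Suppose that they converge to $(X,d,o)$ in the pointed Gromov--Hausdorff sense.
\begin{enumerate}
\item The Riemannian measures converge to the Hausdorff measure $\mathcal H^n$ of $X$.
\item At every $x\in X$ the limit $\lim_{r\to0}\mathcal H^n(B(x,r))/(\omega_nr^n)$ exists and lies in $(0,1]$, and every tangent cone is a metric cone.
\item If $X$ is a closed Riemannian manifold, then $M_i$ is diffeomorphic to $X$ for all large $i$.
\end{enumerate}
\end{theorem}

For a pointwise lower bound on Ricci curvature these are theorems of Colding \cite{Col97} and Cheeger--Colding \cite{CC97}. Under a strong Kato bound, see \cite{CMT24,CMT22,CMT23}.

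\section{Connection for manifolds with a Dynkin bound}\label{Sec:Connection}

The heat kernel enters the comparison theorems only through the construction of one auxiliary function.

\begin{definition}
Let $\beta>0$, $0<a\leq1$ and $\Lambda\geq0$. A \emph{$(\beta,a,\Lambda)$-gauge} is a smooth function $\phi$ on $M$ such that
\[
 a\leq\phi\leq1,\qquad \Ric\geq\Big(\beta\,\frac{\Delta\phi}{\phi}-\Lambda\Big)g .
\]
\end{definition}

\begin{lemma}\label{Lem:Gauge}
Suppose that $T<\infty$ and $k_T(M,g)<\kappa<\beta$. Then there is a $(\beta,a,\Lambda)$-gauge with $a=1-\kappa/\beta$ and $\Lambda=\kappa/(aT)$.
\end{lemma}

\begin{proof}
Choose a smooth function $V$ with $\Ric_-\leq V\leq\Ric_-+(\kappa-k_T)/T$, and set
\[
 v_t=\int_0^tP_\tau V\,d\tau,\qquad w=\frac1T\int_0^Tv_t\,dt .
\]
Since $P_\tau1\leq1$, we have $0\leq v_t\leq\kappa$ for $t\leq T$. Hence $0\leq w\leq\kappa$, and $v_t\leq2\kappa$ for $t\leq2T$. If $V$ has compact support, then $\Delta v_t=P_tV-V=\partial_tv_t-V$, and so
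\begin{equation}\label{wEqn}
 \Delta w=\frac{v_T}{T}-V .
\end{equation}
In general, multiply $V$ by an increasing sequence of cutoff functions. The corresponding functions $v$ and $w$ increase and are bounded. By interior parabolic and elliptic estimates they converge locally smoothly on $(0,2T)\times M$ and on $M$. Thus $w$ is smooth and \eqref{wEqn} holds.

Let $\phi=1-(\kappa-w)/\beta$. Then $a\leq\phi\leq1$, and
\[
 \beta\,\frac{\Delta\phi}{\phi}=\frac{v_T}{T\phi}-\frac V\phi\leq\frac{\kappa}{aT}-V\leq\Lambda-\Ric_- .\qedhere
\]
\end{proof}

Next we turn a gauge into a pointwise curvature bound. For $N>n$ or $N\leq1$, put
\[
 \beta(N)=\frac{N-n}{(n-2)(N-2)} .
\]
As $N$ runs through $(n,\infty)$, this increases from $0$ to $\frac1{n-2}$. On the other hand, $\beta(1)=\gamma$.

\begin{proposition}\label{Prop:Conformal}
Let $\beta=\beta(N)$, let $\phi>0$ be smooth, and set $\tg=\phi^{2\beta}g$ and $f=(n-2)\beta\log\phi$. Then the Bakry--\'Emery tensor of $(M,\tg,f)$ is
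\[
 \Ric_f^N=\Ric_g-\beta\,\frac{\Delta\phi}{\phi}\,g+\frac{\beta}{\phi^2}\big(|\nabla\phi|^2g-d\phi\otimes d\phi\big).
\]
In particular, $\Ric_f^N\geq-\Lambda g$ if $\phi$ is a $(\beta,a,\Lambda)$-gauge.
\end{proposition}

\begin{proof}
Write $\sigma=\beta\log\phi$, so that $\tg=e^{2\sigma}g$. The formulas for a conformal change are
\begin{align*}
 \Ric_{\tg}&=\Ric_g-(n-2)(\Hess\sigma-d\sigma\otimes d\sigma)-\big(\Delta\sigma+(n-2)|\nabla\sigma|^2\big)g,\\
 \Hess_{\tg}\sigma&=\Hess\sigma-2\,d\sigma\otimes d\sigma+|\nabla\sigma|^2g .
\end{align*}
Since $f=(n-2)\sigma$, the Hessians cancel in $\Ric_f^N$, and
\[
 \Ric_f^N=\Ric_g-(\Delta\sigma)g-\Big(n-2+\frac{(n-2)^2}{N-n}\Big)d\sigma\otimes d\sigma .
\]
The expression in large parentheses equals $1/\beta$. Now substitute $\Delta\sigma=\beta\Delta\phi/\phi-\beta|\nabla\phi|^2/\phi^2$. The last term in the statement is non-negative by the Cauchy--Schwarz inequality.
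\end{proof}

When $N=1$ we have $f=(n-1)\log\phi$. So $\alpha=d\log\phi$, and the proposition gives \eqref{Key}. In this case
\begin{equation}\label{RicAlpha}
 \Ric^{\nabla^\alpha}=\Ric_f^1=\Ric_{\tg}+(n-1)\frac{\Hess_{\tg}\phi}{\phi},\qquad ds=\phi^{-2}dt .
\end{equation}

\section{Comparison principles}\label{Sec:Comp}

In the first two subsections $\phi$ is a $(\gamma,a,\Lambda)$-gauge and $\tg=\phi^{2\gamma}g$. A tilde marks objects defined by $\tg$. We have $1<\gamma\leq2$ and
\begin{equation}\label{BiLip}
 a^\gamma d\leq\widetilde d\leq d,\qquad a^{n\gamma}\,dvol_g\leq dvol_{\tg}\leq dvol_g .
\end{equation}
In particular, $\tg$ is complete.

\subsection{Volume element comparison}

Write $dvol_{\tg}=\mathcal A(t,\theta)\,dt\,d\theta$ in $\tg$-polar coordinates about a point, with $\mathcal A=0$ from the cut locus on. The next lemma is the volume element comparison of \cite{WY16} for our connection. We include its short proof.

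\begin{lemma}\label{Lem:Element}
For $0<t_1\leq t_2$,
\[
 \mathcal A(t_2,\theta)\leq Q(t_2)\Big(\frac{t_2}{t_1}\Big)^{n-1}\mathcal A(t_1,\theta),\qquad Q(t)=a^{-3(n-1)}\exp\Big(\frac{\Lambda t^2}{6a^4}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that the unit speed $\tg$-geodesic $c$ in the direction $\theta$ has no cut point in $(0,t_2]$. Let $J=\mathcal A^{1/(n-1)}$, and let primes denote derivatives in $t$ along $c$. The Riccati equation gives $(n-1)J''\leq-\Ric_{\tg}(c',c')J$.

Put $y=J/\phi$ and $s(t)=\int_0^t\phi^{-2}$. Then $dy/ds=J'\phi-J\phi'$. By \eqref{RicAlpha} and Proposition~\ref{Prop:Conformal},
\[
 \frac{d^2y}{ds^2}=\phi^4\Big(\frac{J''}{J}-\frac{\phi''}{\phi}\Big)y\leq-\frac{\phi^4}{n-1}\Ric^{\nabla^\alpha}(c',c')\,y\leq\frac{\Lambda\phi^{4-2\gamma}}{n-1}\,y\leq b^2y,
\]
where $b^2=\Lambda/(n-1)$. Here we used $g(c',c')=\phi^{-2\gamma}$, $\phi\leq1$ and $\gamma\leq2$.

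Let $\sn(s)=\sinh(bs)/b$, or $\sn(s)=s$ if $b=0$. The function $\sn\,\frac{dy}{ds}-y\,\frac{d\,\sn}{ds}$ vanishes at $s=0$ and is non-increasing. So $y/\sn$ is non-increasing. Since $t\leq s(t)\leq a^{-2}t$ and $s\leq\sn(s)\leq se^{b^2s^2/6}$, we get
\[
 \frac{J(t_2)}{J(t_1)}\leq\frac1a\cdot\frac{\sn(s(t_2))}{\sn(s(t_1))}\leq\frac{1}{a^3}\cdot\frac{t_2}{t_1}\exp\Big(\frac{b^2t_2^2}{6a^4}\Big).
\]
Raise this to the power $n-1$.
\end{proof}

\subsection{Global comparisons}

\begin{theorem}\label{Thm:GaugeVol}
If $(M,g)$ has a $(\gamma,a,\Lambda)$-gauge, then for $x\in M$ and $0<r\leq R$,
\[
 \frac{|B(x,R)|}{R^n}\leq a^{-7n}\exp\Big(\frac{\Lambda R^2}{6a^4}\Big)\frac{|B(x,r)|}{r^n}.
\]
\end{theorem}

\begin{proof}
Let $r'=a^\gamma r$. Apply Lemma~\ref{Lem:Element} with $t_2=(R/r')t_1$, and integrate over $t_1\in(0,r')$ and $\theta$. This gives
\[
 \mathrm{vol}_{\tg}\widetilde B(x,R)\leq Q(R)(R/r')^n\,\mathrm{vol}_{\tg}\widetilde B(x,r').
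\]
By \eqref{BiLip}, $B(x,R)\subset\widetilde B(x,R)$ and $\widetilde B(x,r')\subset B(x,r)$. Hence
\[
 |B(x,R)|\leq a^{-2n\gamma}Q(R)(R/r)^n|B(x,r)| .
\]
Finally, $2n\gamma+3(n-1)\leq7n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Vol}]
Suppose that $T<\infty$. Apply Lemma~\ref{Lem:Gauge} with $\beta=\gamma$ and any $\kappa'\in(\kappa,\gamma)$ in place of $\kappa$. Use Theorem~\ref{Thm:GaugeVol}, and let $\kappa'\to\kappa$. The case $T=\infty$ follows by letting a finite $T$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:PI}]
Since $k_{r^2}\leq\kappa$, Lemma~\ref{Lem:Gauge} provides a $(\gamma,a,\Lambda)$-gauge for which $a^{-1}$ and $\Lambda r^2$ are bounded in terms of $n$ and $\kappa$.

(1) We use the segment argument of Cheeger--Colding \cite{CC96}, with the geodesics of $\nabla^\alpha$. For almost every pair $y,z\in B$ there is a unique minimizing unit speed $\tg$-geodesic $c_{yz}:[0,\ell]\to M$ from $y$ to $z$. We have $\ell<2r$, and $c_{yz}$ has $g$-length less than $2a^{-2}r$. It therefore stays in $B^*=B(x,2a^{-2}r)$. With $F=|\nabla u|^p1_{B^*}$, H\"older's inequality gives
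\[
 |u(y)-u(z)|^p\leq Cr^{p-1}\Big(\int_{\ell/2}^{\ell}F(c_{yz}(t))\,dt+\int_{\ell/2}^{\ell}F(c_{zy}(t))\,dt\Big).
\]
Fix $y$ and use polar coordinates about it. By Lemma~\ref{Lem:Element}, $\mathcal A(\ell,\theta)\leq2^{n-1}Q(2r)\mathcal A(t,\theta)$ for $\ell/2\leq t\leq\ell\leq2r$. Thus
\begin{align*}
 \int_B\int_{\ell/2}^{\ell}F(c_{yz}(t))\,dt\,dvol_{\tg}(z)
 &\leq\int_{S^{n-1}}\int_0^{2r}\int_{\ell/2}^{\ell}F(\widetilde{\exp}_y(t\theta))\,\mathcal A(\ell,\theta)\,dt\,d\ell\,d\theta\\
 &\leq2^nQ(2r)\,r\int_MF\,dvol_{\tg}.
\end{align*}
The second term is handled in the same way with $z$ fixed. By \eqref{BiLip},
\[
 \int_B\int_B|u(y)-u(z)|^p\leq Cr^p|B|\int_{B^*}|\nabla u|^p,
\]
and Jensen's inequality proves (1).

(2) Volume doubling and (1) with $p=2$ imply a scale invariant local Sobolev inequality. By Moser iteration they give the mean value inequality for subsolutions of uniformly elliptic equations in divergence form, and the Harnack inequality \cite[Chapter 5]{SC02}. On balls of radius at most $r$, the constants depend only on $n$, $\kappa$ and the ellipticity.

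Let $u$ be harmonic and $\psi=|\nabla u|^{1/\gamma}$. Where $\nabla u\neq0$, the Bochner formula and Yau's inequality $|\Hess u|^2\geq\frac n{n-1}|\nabla|\nabla u||^2$ give
\[
 \Delta\psi\geq\frac1\gamma\,\frac{\Ric(\nabla u,\nabla u)}{|\nabla u|^2}\,\psi\geq\Big(\frac{\Delta\phi}{\phi}-\Lambda\Big)\psi .
\]
So $h=\psi/\phi$ satisfies
\[
 \operatorname{div}(\phi^2\nabla h)=\phi\Delta\psi-\psi\Delta\phi\geq-\Lambda\phi^2h
\]
where $h>0$. For $\varepsilon>0$, the locally Lipschitz function $\max\{h,\varepsilon\}$ satisfies the same inequality weakly on $B$. Apply the mean value inequality and let $\varepsilon\to0$. Using H\"older's inequality, we obtain
\[
 |\nabla u|(x)^{2/\gamma}\leq C\fint_{B(x,r/4)}|\nabla u|^{2/\gamma}\leq C\Big(\fint_{B(x,r/4)}|\nabla u|^2\Big)^{1/\gamma}.
\]
By the Caccioppoli inequality, $|\nabla u|(x)\leq Cr^{-1}\sup_{B(x,r/2)}|u|$. The mean value inequality for $|u|$ now gives the first estimate, and the Harnack inequality gives the second.
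\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{Cor:Analysis}]
By the theorem of Grigor'yan and Saloff-Coste, doubling and the $L^2$ Poincar\'e inequality up to scale $\sqrt T$ imply the stated bounds on $H$ \cite[Chapter 5]{SC02}. The Liouville property follows from Theorem~\ref{Thm:PI}(2) with $r\to\infty$.

On a non-compact manifold with doubling and the $L^2$ Poincar\'e inequality at all scales, the Riesz transform is bounded on $L^p$ for $1<p\leq2$ \cite{CD99}. For $p>2$ it is bounded provided that
\[
 \Big(\fint_{B(x,r)}|\nabla u|^p\Big)^{1/p}\leq\frac Cr\fint_{B(x,2r)}|u|
\]
for all $x$, all $r$ and all harmonic functions $u$ on $B(x,2r)$ \cite{CJKS20}. This follows from Theorem~\ref{Thm:PI}(2) and doubling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Top}]
By Theorem~\ref{Thm:Vol}, a ball of radius $R$ contains at most $C(R/r)^n$ disjoint balls of radius $r\leq R$, where $C=C(n,\kappa,R^2/T)$. This proves (1).

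For (2), scale so that $T=1$, and let $D=\diam(M)$. A gauge lifts to every Riemannian cover, so Theorem~\ref{Thm:GaugeVol} holds on all covers of $M$. In particular, each ball of radius $4$ in the universal cover is covered by $C(n,\kappa)$ balls of radius $1$. By \cite[Corollary 11.17]{BGT12}, the deck transformations that move a given point less than some $\varepsilon_0(n,\kappa)>0$ generate a virtually nilpotent group. If $3D<\varepsilon_0$, they generate $\pi_1(M)$.

Now let $b=b_1(M)$, and take a point $x$ in the cover with deck group $\mathbb Z^b$. By Gromov's lemma \cite[Chapter 7]{Pet16}, there is a subgroup of rank $b$ with a basis whose elements move $x$ by at most $2D$, and whose non-trivial elements all move $x$ by more than $D$. Suppose that $b>n$, and let $\ell$ be a positive integer. Then $B(x,(2(n+1)\ell+\frac12)D)$ contains $(\ell+1)^{n+1}$ disjoint translates of $B(x,D/2)$. If the larger radius is at most $1$, it follows that
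\[
 (\ell+1)^{n+1}\leq C(n,\kappa)\,(4(n+1)\ell+1)^n .
\]
Choose $\ell=\ell(n,\kappa)$ for which this is false. We get a contradiction when $D$ is small enough.
\end{proof}

\section{Limit spaces}\label{Sec:Limits}

We use the following facts about $\RCD(K,N)$ spaces with $N<\infty$.

\begin{enumerate}
\item[(R1)] A complete weighted manifold with $\Ric_f^N\geq K$, $N>n$, is $\RCD(K,N)$. The condition is closed under pointed measured Gromov--Hausdorff convergence, also when $K$ and $N$ converge \cite{EKS15,GMS15}.
\item[(R2)] If the balls about a point $y$ of an $\RCD(0,n)$ space have measure $cr^n$ for all $r$, then the space is a metric cone with vertex $y$ \cite{DG16}.
\item[(R3)] Up to a null set, an $\RCD(K,N)$ space is a countable union of bi-Lipschitz images of subsets of $\R^k$, $k\leq N$. Its tangent cones are Euclidean almost everywhere \cite{MN19}.
\item[(R4)] Along a convergent sequence of $\RCD(K,N)$ spaces, uniformly bounded and uniformly Lipschitz harmonic functions on balls subconverge to a harmonic function, strongly in $W^{1,2}$ on smaller balls. On smaller balls, every harmonic function on the limit is a strong $W^{1,2}$ limit of harmonic functions \cite{AH18}.
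\item[(R5)] A line in an $\RCD(0,n)$ space splits off isometrically, with its Lebesgue measure \cite{Gig13}. If $u^1,\dots,u^n$ are harmonic on such a space and have orthonormal gradients, then $(u^1,\dots,u^n)$ is an isometry onto $\R^n$ \cite[Lemma 1.21]{ABS19}.
\end{enumerate}

\subsection{Sequences with $k_1\to0$}

The first lemma is due to Carron, Mondello and Tewodrose \cite{CMT24,CMT23}.

\begin{lemma}\label{Lem:RCD}
Suppose that $k_1(M_j,g_j)\to0$. Then every pointed measured limit of the $M_j$, with measures that are constant multiples of the Riemannian ones, is $\RCD(0,n)$.
\end{lemma}

\begin{proof}
Choose $\kappa_j>k_1(M_j,g_j)$ with $\kappa_j\to0$, and let $\beta_j=\sqrt{\kappa_j}$. For large $j$ we have $\beta_j=\beta(N_j)$, with $N_j>n$ and $N_j\to n$. Lemma~\ref{Lem:Gauge} gives gauges $\phi_j$ that tend to $1$ uniformly, with $\Lambda_j\to0$. By Proposition~\ref{Prop:Conformal}, the spaces $(M_j,\phi_j^{2\beta_j}g_j,\phi_j^{2\beta_j}dvol_{g_j})$ are $\RCD(-o(1),N_j)$. They have the same limits as the $M_j$, so (R1) applies.
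\end{proof}

The weighted spaces in this proof have the same Dirichlet energy as the $M_j$, and hence the same harmonic functions. So (R4) applies to the $M_j$.

\begin{proposition}\label{Prop:Euclid}
Suppose that $k_1(M_j,g_j)\to0$. Then $(M_j,g_j,x_j)$ converges to $\R^n$ if and only if $|B(x_j,R)|\to\omega_nR^n$ for every $R>0$.
\end{proposition}

\begin{proof}
For each fixed $R$ we have $k_{R^2}\to0$. So by Theorem~\ref{Thm:Vol},
\begin{equation}\label{Upper}
 \limsup_{j\to\infty}\,\sup_{z\in M_j}|B(z,R)|\leq\omega_nR^n .
\end{equation}

Suppose that the volumes converge, and let $(Y,\nu)$ be a subsequential limit. It is $\RCD(0,n)$ and its asymptotic volume ratio is $1$. By the Bishop--Gromov inequality on $Y$ and \eqref{Upper}, $\nu(B(z,r))=\omega_nr^n$ for all $z$ and $r$. By (R2), $Y$ is a cone about each of its points. Choosing a point with a Euclidean tangent cone shows that $Y$ is Euclidean, and the volumes show that its dimension is $n$.

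For the converse we follow the degree argument of \cite{Che01}. By scaling and \eqref{Upper}, it suffices to prove that $\liminf|B(x_j,1)|\geq\omega_n$. By (R5), any limit of the normalized measures is a multiple of Lebesgue measure. By (R4) and Theorem~\ref{Thm:PI}(2), there are uniformly Lipschitz harmonic maps $u_j:B(x_j,4)\to\R^n$ that converge uniformly to the identity and satisfy
\[
 \fint_{B(x_j,4)}e_j\to0,\qquad e_j=\sum_{k,l}\big|\langle\nabla u_j^k,\nabla u_j^l\rangle-\delta_{kl}\big| .
\]
By doubling and the maximal inequality, there are points $y_j$ with $d(x_j,y_j)\to0$ and
\begin{equation}\label{Maximal}
 \sup_{r\leq1}\fint_{B(y_j,r)}e_j\to0 .
\end{equation}
In particular, $du_j$ is invertible at $y_j$ for large $j$.

We claim that, for large $j$, the point $y_j$ is the only preimage of $u_j(y_j)$ in $B(x_j,1)$. Otherwise there is a second preimage $z_j$ along a subsequence, and $r_j=d(y_j,z_j)\to0$. The metrics $r_j^{-2}g_j$ still have $k_1\to0$, so they subconverge to an $\RCD(0,n)$ space. By (R4) and \eqref{Maximal}, the maps $(u_j-u_j(y_j))/r_j$ subconverge to a harmonic map whose components have orthonormal gradients. By (R5) this map is an isometry. But it takes the same value at two points at distance $1$, which proves the claim.

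Fix $\varepsilon>0$. For large $j$, the image of $\partial B(x_j,1)$ misses the ball of radius $1-\varepsilon$ about the origin. By the claim, $u_j|_{B(x_j,1)}$ has degree $1$ modulo $2$ over this ball, and so covers it. The area formula gives
\[
 \omega_n(1-\varepsilon)^n\leq\int_{B(x_j,1)}|\det du_j|\leq\int_{B(x_j,1)}(1+Ce_j)=(1+o(1))\,|B(x_j,1)| .\qedhere
\]
\end{proof}

\subsection{Structure of non-collapsed limits}

\begin{proof}[Proof of Theorem~\ref{Thm:Limits}]
Apply Theorem~\ref{Thm:Vol} with $T=R^2$ and $\kappa=\eta(R^2)$. For small $R$ and all $i$, we get
\begin{equation}\label{Mono}
 \frac{|B(x,R)|}{R^n}\leq E(R)\,\frac{|B(x,r)|}{r^n}\quad(0<r\leq R),\qquad |B(x,R)|\leq E(R)\,\omega_nR^n,
\end{equation}
where $E(R)\to1$ as $R\to0$. Let $\mu$ be a subsequential limit of the Riemannian measures. It satisfies the same inequalities. By non-collapsing and Theorem~\ref{Thm:Vol}, it is locally Ahlfors $n$-regular, and so it is locally comparable to $\mathcal H^n$.

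Fix $x\in X$ and let $\vartheta(r)=\mu(B(x,r))/(\omega_nr^n)$. By \eqref{Mono},
\[
 \vartheta(R)\leq E(R)\liminf_{r\to0}\vartheta(r).
\]
Letting $R\to0$ shows that $\vartheta(r)$ has a limit $\vartheta_x$, which lies in $(0,1]$. Let $Y$ be a tangent cone at $x$, obtained from scales $r_j\to0$. Give it a limit $\nu$ of the measures $r_j^{-n}\mu$. The balls about the base point have $\nu$-measure $\vartheta_x\omega_nr^n$. By a diagonal argument, $(Y,\nu)$ is a limit of manifolds $(M_{i_j},r_j^{-2}g_{i_j})$ with their Riemannian measures, and these have $k_1\leq\eta(r_j^2)\to0$. By Lemma~\ref{Lem:RCD} and (R2), $Y$ is a metric cone. By Proposition~\ref{Prop:Euclid}, $\vartheta_x=1$ if $Y=\R^n$.

To finish (1) and (2) we show that $\mu=\mathcal H^n$. Fix $N\in(n,n+1)$, and choose $T$ with $\eta(T)<\beta(N)$. By Lemma~\ref{Lem:Gauge}, Proposition~\ref{Prop:Conformal} and (R1), $X$ is bi-Lipschitz to an $\RCD(K,N)$ space whose measure is comparable to $\mu$. By (R3), $X$ is $n$-rectifiable. By Kirchheim's theorem \cite{Kir94} and Ahlfors regularity, at almost every point $\mathcal H^n$ has density $1$ and the tangent cones are $n$-dimensional normed spaces. These are $\RCD(0,n)$, so they are Euclidean by (R5). Hence $\vartheta_x=1$ almost everywhere, and differentiation of measures gives $\mu=\mathcal H^n$.

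Now suppose that $X$ is a closed Riemannian manifold. Its dimension is $n$ by (2). We claim that for each $\varepsilon>0$ there is $r_0>0$ such that, for large $i$, every ball of radius $r\leq r_0$ in $M_i$ is $\varepsilon r$-close to a Euclidean ball in the Gromov--Hausdorff distance. Otherwise there are balls $B(x_j,r_j)\subset M_{i_j}$ for which this fails, with $r_j\to0$ and $i_j\to\infty$. Put
\[
 R_j=\big(r_j+d_{GH}(M_{i_j},X)\big)^{1/2}.
\]
Then $(M_{i_j},R_j^{-2}g_{i_j},x_j)$ converges to $\R^n$, so $|B(x_j,R_j)|/R_j^n\to\omega_n$ by Proposition~\ref{Prop:Euclid}. Since $R_j/r_j\to\infty$, \eqref{Mono} gives $|B(x_j,Rr_j)|/r_j^n\to\omega_nR^n$ for every $R$. By Proposition~\ref{Prop:Euclid} again, $(M_{i_j},r_j^{-2}g_{i_j},x_j)$ converges to $\R^n$. This is a contradiction.

By the Reifenberg theorem of \cite[Appendix 1]{CC97}, there is $\varepsilon(n)>0$ such that two closed Riemannian $n$-manifolds are diffeomorphic if both have the property in the claim with $\varepsilon=\varepsilon(n)$, and their Gromov--Hausdorff distance is small enough compared to $r_0$. This proves (3).
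\end{proof}

\section{Examples}\label{Sec:Examples}

We estimate $k_T$ with a barrier. Suppose that $M$ has bounded curvature, that $W\geq0$ is smooth with $W$ and $\Delta W$ bounded, and that $-\Delta W\geq\Ric_--\,c$ for a constant $c\geq0$. Integrating $\frac{d}{dt}P_tW=P_t\Delta W$ gives
\begin{equation}\label{Barrier}
 \int_0^TP_t\Ric_-\,dt\leq W-P_TW+cT .
\end{equation}

\begin{example}\label{Ex:Neck}
For $0<\delta<1$, let $\rho$ be a smooth, even, convex function with $\rho(r)=1+|r|$ for $|r|\geq\delta$. Then $|\rho'|\leq1$ and $\rho\geq1+|r|$ everywhere, and $\rho\leq1+\delta$ on $[-\delta,\delta]$. Let $N_\delta$ be $\R\times S^{n-1}$ with the metric $dr^2+\rho^2g_{S^{n-1}}$. It has two ends, each isometric to the exterior of a Euclidean ball. The eigenvalues of its Ricci tensor are
\[
 -(n-1)\frac{\rho''}{\rho}\qquad\text{and}\qquad-\frac{\rho''}{\rho}+(n-2)\frac{1-\rho'^2}{\rho^2},
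\]
so $\Ric_-=(n-1)\rho''/\rho$. The smooth even function
\[
 w(r)=(n-1)\int_{|r|}^\infty\rho(t)^{1-n}\int_0^t\rho''(\tau)\rho(\tau)^{n-2}\,d\tau\,dt
\]
solves $-\Delta w=\Ric_-$. It is non-increasing in $|r|$, and it is a constant multiple of $(1+|r|)^{2-n}$ for $|r|\geq\delta$. Since $\int_0^\infty\rho''=1$, we have
\begin{equation}\label{wBounds}
 0<w\leq\gamma(1+\delta)^{n-2}(1+|r|)^{2-n},\qquad w\geq2^{2-n}\ \text{ on }\{|r|\leq1\}.
\end{equation}
By \eqref{Barrier}, $k_\infty(N_\delta)\leq\gamma(1+\delta)^{n-2}$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{Thm:Sharp}]
(1) We first show that for every $T<\infty$ there is $\delta$ with $k_T(N_\delta)<\gamma$. Let $q=\max\{1-r^2,0\}$ and $\zeta=q^3$. Since $|\rho'/\rho|\leq1$,
\[
 \Delta\zeta\geq24q-(24+6n)q^2\geq-C_n\zeta,
\]
where $C_n$ depends only on $n$. Hence $P_T\zeta\geq e^{-C_nT}\zeta$. Also $w\geq2^{2-n}\zeta$, so \eqref{Barrier} and \eqref{wBounds} give
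\[
 \int_0^TP_t\Ric_-\,dt\leq\gamma(1+\delta)^{n-2}(1+|r|)^{2-n}-2^{2-n}e^{-C_nT}\zeta(r).
\]
For $\delta=0$, the supremum over $r$ of the right side is strictly less than $\gamma$. The same is therefore true for small $\delta$.

Let $x\in\{r=0\}$ and $R=\sqrt T$, with $T$ large. The ball $B=B(x,R)$ is invariant under $r\mapsto-r$ and contains $\{|r|<R-2\pi\}$. Fix a smooth odd function $u(r)$ that equals $1$ for $r\geq1$. Then $u_B=0$ and $\int_B|u|^p\geq c_nR^n$ with $c_n>0$, while $\int_{N_\delta}|\nabla u|^p$ is bounded independently of $\delta$. For $p<n$, the constant in the Poincar\'e inequality therefore tends to infinity with $T$.

The function $v(r)=\int_0^r\rho^{1-n}$ is harmonic, with $|v|\leq1$ and $|\nabla v|(x)\geq2^{1-n}$. So the constant in the gradient estimates, applied to $v$ and to $2+v$, also tends to infinity. Rescaling gives examples with any prescribed finite $T$.

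(2) Take $N_\delta$ with $\gamma(1+\delta)^{n-2}<\kappa$. The function $v$ above is bounded and harmonic. On a manifold with two Euclidean ends, the Riesz transform is unbounded on $L^p$ for $p\geq n$ \cite{CCH06}.

(3) Fix $\delta$ as in (2). Let $\mathbb T_0,\dots,\mathbb T_m$ be copies of $\R^n/\mathbb Z^n$. Choose distinct points $p_1,\dots,p_m\in\mathbb T_0$, points $q_i\in\mathbb T_i$, and $b>0$ so small that the balls of radius $3b$ about these points are embedded and disjoint. For $\varepsilon<b/2$, scale the lengths in $N_\delta$ by $\varepsilon$ and put $z=\varepsilon(1+|r|)$. Replace each pair $B(p_i,2b)\sqcup B(q_i,2b)$ by the region $\{z<2b\}$ of the scaled neck. Where $|r|\geq\delta$, the function $z$ is the Euclidean distance to $p_i$ or to $q_i$. So we obtain a smooth metric on the connected sum, which is flat outside the regions $\{|r|\leq\delta\}$.

Let $\chi(z)$ be a cutoff that equals $1$ for $z\leq b$ and has support in $\{z<2b\}$. Define $W=\chi(z)w$ on each neck and $W=0$ elsewhere. For $z\geq b$ we have $w=c_\delta\varepsilon^{n-2}z^{2-n}$ with $c_\delta$ constant. Hence $-\Delta W\geq\Ric_--\,C\varepsilon^{n-2}$, with $C$ independent of $\varepsilon$. By \eqref{Barrier},
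\[
 k_T\leq\gamma(1+\delta)^{n-2}+CT\varepsilon^{n-2},
\]
which is less than $\kappa$ for small $\varepsilon$.

Going around the removed balls of radius $\varepsilon(1+\delta)$ increases lengths in each torus by a factor of at most $\pi/2$. So the diameter is at most $\frac{3\pi}{4}\sqrt n+O(\varepsilon)\leq3\sqrt n$. Finally, the point of $\mathbb T_i$ farthest from $q_i$ is at distance at least $\frac12\sqrt n-2\varepsilon>\frac12$ from the curved part of its neck. These $m$ points are at mutual distance at least $1$.
\end{proof}

\end{document}
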